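\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\cC{\mathcal C}
\def\Ric{\operatorname{Ric}}
\def\scal{\operatorname{scal}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\I{\operatorname{I}}
\def\la{\langle}
\def\ra{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[A universal pinching constant below $1/4$]{Complex Sectional Curvature and a Differentiable Sphere Theorem with a Universal Pinching Constant below $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

A classical problem about positively curved manifolds is to decide what remains of the sphere theorem when the pinching constant is lowered past $1/4$. Let $M^n$ be compact and simply connected, with sectional curvature $1\le K\le 4+\epsilon$. Berger \cite{Be} proved that if $n$ is even and $\epsilon\le\epsilon(n)$, then $M$ is homeomorphic to a sphere or diffeomorphic to a projective space. Abresch and Meyer \cite{AM1,AM2} proved that if $n$ is odd and $\epsilon\le 10^{-6}$, then $M$ is homeomorphic to a sphere and has injectivity radius at least $\pi/\sqrt{\max K}$. Their constant is independent of $n$, but their conclusion is topological.

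After Brendle and Schoen \cite{BS1,BS2} established the differentiable sphere theorem, Petersen and Tao \cite{PT} showed that $M$ is diffeomorphic to a rank one symmetric space if $\epsilon\le\epsilon(n)$. This constant comes from a compactness argument in a fixed dimension, and could a priori tend to zero. The question has remained whether the theorem of Abresch and Meyer holds in the smooth category with a constant independent of the dimension. In particular, can exotic spheres of growing dimension have pinching constants that tend to $1/4$?

We answer both questions.

\begin{theorem}\label{main}
There is a number $\epsilon>0$, independent of the dimension, with the following property. Let $(M^n,g_0)$ be compact with $1\le K\le4+\epsilon$. Suppose that $n$ is odd, or that the universal cover of $M$ is a rational homology sphere. Then the normalized Ricci flow from $g_0$ converges to a metric of constant curvature, so that $M$ is diffeomorphic to a spherical space form. In particular no exotic sphere has a metric with $1\le K\le 4+\epsilon$.
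\end{theorem}

In high dimensions one characteristic class is the only obstruction.

\begin{theorem}\label{high}
There are $\epsilon>0$ and $n_0$ such that, for a compact $(M^n,g_0)$ with $n\ge n_0$ and $1\le K\le4+\epsilon$, the normalized Ricci flow converges to a metric of constant curvature if and only if the Pontryagin class $p_1(M)\in H^4(M;\R)$ vanishes.
\end{theorem}

The proof is by contradiction and gives no numerical value for $\epsilon$. We do not determine the diffeomorphism type when $p_1\neq0$.

For a unit decomposable bivector $v=Z\wedge W$ of $TM\otimes\C$, the number $R(v,\bar v)=R(Z,W,\bar Z,\bar W)$ is its complex sectional curvature. Let $\cC$ be the cone of curvature tensors for which all these numbers are nonnegative. Following Mok \cite{Mok}, Ni and Wolfson \cite{NW} took the second variation of curvature at a null plane, which is a nonnegative block matrix, and applied a trace inequality to it. This shows that the quadratic term $Q(R)$ of the Ricci flow satisfies
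\begin{equation}\label{NW}
R\in\cC,\quad R(v,\bar v)=0\quad\Longrightarrow\quad Q(R)(v,\bar v)\ge0 .
\end{equation}
Once the complex sectional curvature is positive, the normalized flow converges to constant curvature \cite{BS1,NW}.

Our starting point is that this variational argument is insensitive to the dimension, and that its case of equality can be analyzed as $n\to\infty$. In Section 2 we use it to show that a form of $1/4$-pinching is preserved up to a small error. Section 3 gives derivative estimates. In Section 4 we study equality. A null plane at a positive time could resemble one in a complex projective space or one in a ``Cayley plane'' of large dimension, and an approximate Hurwitz theorem excludes the latter. In Section 5 we spread positivity by the heat equation, as in \cite[\S4]{NW}. If the flow fails to converge, the curvature at most points must then resemble that of a projective space. In Section 6 we deduce that $p_1\ne0$, and Section 7 completes the proofs.

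\section{\bf Ricci flow almost preserves $1/4$-pinched flag curvature}

In Sections 2--6, $(M^n,g_0)$ runs through a sequence of compact simply connected manifolds with $n\to\infty$ and $1\le K\le4+o(1)$. After scaling we may assume
$$1+\delta\le K\le4(1+\delta)+\delta^2,\qquad n^{-1/2}\le\delta\to0 .$$
Assertions are meant for all but finitely many terms of the sequence, and constants $C$ are the same for all terms. We write $a\approx b$ for $a-b\to0$, and $a\lesssim b$ for $a\le b+o(1)$. Fix $t_0=\min(10^{-8},\eta_0/100)$, where $\eta_0$ is the absolute constant of Proposition \ref{hurwitz}.

Put $m=n-1$, $E=\Ric/m-g$ and $\rho=\tr E/n$. If $\hat g$ is the Ricci flow from $g_0$, then $g(t)=e^{2t}\hat g\big((1-e^{-2t})/2m\big)$ solves $\partial_tg=-2E$. In moving orthonormal frames \cite{H86}, with $\Box=D_t-\Delta/m$,
\begin{equation}\label{evol}
\Box R=\tfrac1mQ(R)-2R,\qquad \Box E=\tfrac2mR*E .
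\end{equation}
Here $(R*E)_{ik}=R_{ipkq}E_{pq}$ and
$$Q(R)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
In maximum principle arguments the entries of a tensor are extended by radial parallel transport and are $D_t$-parallel. We write $\odot$ for the Kulkarni--Nomizu product, so that $\I=\frac12g\odot g$ has sectional curvature $1$. By polarization, a bound on $|K|$ bounds $R$ on unit vectors, independently of $n$.

Bilinear forms are identified with matrices by $T(U,V)=\la TU,V\ra$. We put $\tau=\tr/n$, $\la T,T'\ra=\tau(T^tT')$ and $|T|^2=\la T,T\ra$, while $\|T\|$ is the operator norm. Define
$$K_X=R(X,\cdot,X,\cdot),\qquad A_{XY}=R(X,Y,\cdot,\cdot).$$
For orthonormal $X,Y$ let $B$ be the symmetric part of $R(X,\cdot,Y,\cdot)$. Its skew part is $\frac12A_{XY}$. Put $H=\frac32A_{XY}-B$. Then
$$\tfrac1nQ(R)(X,Y,X,Y)=2\tau(K_XK_Y)+\tfrac32|A_{XY}|^2-2|B|^2 .$$
For any symmetric $h$, with $a=h(X,X)$, this can be rewritten in two ways:
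\begin{equation}\label{twoways}
\tfrac1nQ(R)(X,Y,X,Y)=2\tau(hK_X)+D_-=8\tau(hK_X)-D_+,
\end{equation}
where
\begin{align*}
D_-&=\tfrac23\la K_X-a,K_Y-h\ra+\tfrac43\big[\la K_X-a,K_Y-h\ra-\tau(H^2)\big]\\
&\qquad+\tfrac23\big[3a\,\tau(K_Y-h)-|H|^2\big],\\
D_+&=\tfrac83\la K_X-a,4h-K_Y\ra+\tfrac43|B|^2+\tfrac23\big[\la 4a-K_X,4h-K_Y\ra+\tau(H^2)\big].
\end{align*}

We use two facts about a block matrix. If $\left(\begin{smallmatrix}P&\pm H^t\\ \pm H&P'\end{smallmatrix}\right)\ge0$ and $P'\le c$ with $c>0$, then
\begin{equation}\label{block}
|\tau(H^2)|\le\tau(PP'),\qquad cP\ge H^tH+c^{-1}H^t(c-P')H .
\end{equation}
The first is the trace inequality of \cite{Mok,NW}. It follows by pairing with the nonnegative matrices $\left(\begin{smallmatrix}P'&\pm H\\ \pm H^t&P\end{smallmatrix}\right)$. The second follows by testing on the vectors $(U,\mp HU/c)$.

Now take
$$h=(1+\delta)(g+\theta E),\qquad\theta=1-e^{-2t}.$$
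By \eqref{evol}, $\Box h=\frac2mR*h-2h$. Let $\varphi=2\delta^2e^{\Lambda t}$, with $\Lambda$ a large constant. We claim that, as long as $t\le t_0$ and $0\le K\le5$, all orthonormal pairs satisfy
\begin{equation}\label{flag}
h(X,X)-\varphi<K(X,Y)<4h(X,X)+\varphi .
\end{equation}
This holds at $t=0$. Suppose that equality first occurs at a pair $X,Y$. For $U,V\perp X,Y$ consider the orthogonal vectors
$$X+sU,\qquad Y+sV-s^2\la U,V\ra X .$$
The coefficient of $s^2$ in their unnormalized sectional curvature is $K_Y(U,U)+K_X(V,V)+2H(U,V)$. Hence, on the complement of $X$ and $Y$,
\begin{equation}\label{second}
\begin{pmatrix}K_Y-h&H^t\\ H&K_X-a\end{pmatrix}\ge-\varphi
\qquad\text{or}\qquad
\begin{pmatrix}4h-K_Y&-H^t\\ -H&4a-K_X\end{pmatrix}\ge-\varphi,
\end{equation}
according as the lower or the upper bound is attained. On that complement we also have $a-\varphi\le K_X\le4a+\varphi$. Passing to the complement changes normalized traces by $O(1/n)$, and $1/n\le\varphi$. So \eqref{block} gives $D_-\ge-C\varphi$ in the first case and $D_+\ge-C\varphi$ in the second, with $C$ independent of $\Lambda$. By \eqref{twoways}, $\Box$ applied to $K-h(X,X)+\varphi$, respectively to $4h(X,X)+\varphi-K$, is at least $(\Lambda-C)\varphi>0$. This contradiction proves the claim.

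Averaging the lower bound in \eqref{flag} over $Y$ gives $E\ge0$, and hence $K\ge1$. Averaging it over $X$ gives $E\ge\theta\rho g/2$. The upper bound gives $K\le4+40t_0$. Thus the assumption $0\le K\le5$ persists, and we have shown the following.

\begin{theorem}\label{flagthm}
The flow exists on $[0,t_0]$. There it satisfies $1\le K\le4+40t_0$ and $E\ge\theta\rho g/2\ge0$, and \eqref{flag} holds with $\varphi\le C\delta^2$.
\end{theorem}

In particular, up to $C\delta^2$, the curvatures of two planes with a common line have ratio at most $4$. This is the flag pinching of Andrews--Nguyen \cite{AN} and Ni--Wilking \cite{NWi}. The latter showed that it implies $R\in\cC$. We need a version with remainder terms, and argue as in \cite[\S3]{NW} and \cite{YZ}. For an orthonormal four-frame put
$$\Sigma_\pm=2K_{12}+2K_{34}+K_{13}+K_{14}+K_{23}+K_{24}\pm6R_{1234}.$$
Berger's identity is
\begin{multline}\label{berger}
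\tfrac12\Sigma_\pm=K(e_1+e_3,e_2\pm e_4)+K(e_1-e_3,e_2\mp e_4)\\+K(e_1-e_4,e_2\pm e_3)+K(e_1+e_4,e_2\mp e_3).
\end{multline}
It gives $|R_{1234}|\le2+27t_0$ and $\Sigma_+\le4\Sigma_-+C\delta^2$. Let $\kappa$ be the least of $K_{13},K_{14},K_{23},K_{24}$, and let $4\kappa+d$ be their sum. Put $d'=8\kappa-K_{12}-K_{34}$, so that $d'\ge-C\delta^2$. Then
$$R_{1234}\le2\kappa+d/10-d'/5+C\delta^2 .$$

Every complex plane has a basis $Z=e_1+i\mu e_2$, $W=e_3+i\nu e_4$ with $\mu,\nu\in[0,1]$; one diagonalizes the bilinear inner product in a unitary basis. For this basis
$$R(Z,W,\bar Z,\bar W)=K_{13}+\nu^2K_{14}+\mu^2K_{23}+\mu^2\nu^2K_{24}-2\mu\nu R_{1234}.$$
If $\min(\mu,\nu)\le\frac12$, then $(1+\mu^2)(1+\nu^2)\ge5\mu\nu$, and this number is at least $\frac1{10}$. Otherwise
\begin{equation}\label{remainder}
R(Z,W,\bar Z,\bar W)\ge\kappa\big[(1+\mu^2)(1+\nu^2)-4\mu\nu\big]+\tfrac d{80}+\tfrac{d'}{10}-C\delta^2 .
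\end{equation}

\begin{corollary}\label{almost}
On $[0,t_0]$ we have $R+C\delta^2\I\in\cC$.
\end{corollary}

\section{\bf Estimates independent of the dimension}

For a one-form $T$ with values in curvature tensors let
$$\|T\|_*^2=\sup\sum_{p,q}T_p(X,Y,Z,e_q)^2,$$
the supremum being over unit vectors. The following is a form of Shi's estimate.

\begin{proposition}\label{shi}
On $[t_0/2,t_0]$ we have $\|\nabla R\|_*+\|\Box\nabla R\|_*\le C\sqrt n$.
\end{proposition}

\begin{proof}
By Hamilton's commutation formula \cite{H93}, $m\Box\nabla_pR$ is a linear combination of $m\nabla_pR$, $\nabla_pQ(R)$ and $\sum_bR(e_p,e_b)\cdot\nabla_bR$. The last two are sums of contractions of $R$ with $\nabla R$ over two indices $b,c$. Insert $X,Y,Z$, leave $p,q$ free, and put $D=\|\nabla R\|_*$. There are three cases.

If $R$ carries neither $p$ nor $q$, it is a matrix in $b,c$ of bounded operator norm. It is then a sum of $n$ bounded matrices of rank one, and the contraction has norm at most $CnD$.

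If $R$ carries one of $p,q$, it defines a map $\R^n\otimes\R^n\to\R^n$ of norm at most $C\sqrt n$. The factor $\nabla R$ has Euclidean norm at most $\sqrt nD$.

If $R$ carries both, it defines an endomorphism of $\R^n\otimes\R^n$ of norm at most $Cn$, by the singular value decomposition. The factor $\nabla R$ has norm at most $D$.

Hence $\|\Box\nabla R\|_*\le CD$. Also $\Box R$ is bounded on unit vectors. So the function
$$w=\tfrac tm\sum_{p,q}\nabla_pR(X,Y,Z,e_q)^2+\sum_qR(X,Y,Z,e_q)^2$$
on unit triples satisfies $\Box w\le C+C\sup w$, and therefore $w\le C$.
\end{proof}

We write $\E$ for expectation; random unit vectors are uniformly distributed. Define a self-adjoint operator $L$ on skew matrices by
$$LJ=\tfrac12\E_uA_{u,Ju},\qquad\text{that is,}\qquad (LJ)(X,Y)=\tfrac12\la A_{XY},J\ra .$$
It is the curvature operator divided by $n$, and $\|LJ\|\le C|J|$. Let $\lambda>0$ be its largest eigenvalue. As $n\to\infty$, $\lambda$ tends to $0$ on the unit sphere and to $1$ on complex projective space. Put $N=1-L$ and $\omega=\delta+\rho$. Note that $\Box\omega\ge0$.

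\begin{corollary}\label{lip}
On $[t_0/2,t_0]$, for unit vectors,
$$|(\Box Q(R))(X,Y,U,V)|\le Cn,\qquad \|\nabla_XL\|\le C,\qquad|\nabla\rho|\le C.$$
\end{corollary}

\begin{proof}
We have $\Box Q(R)=2Q(R,\Box R)-\frac2m\sum_pQ(\nabla_pR)$, and the last sum is at most $Cn\|\nabla R\|_*^2$ on unit vectors. This gives the first bound. The second Bianchi identity gives $|(\nabla_XA)_{YZ}|\le2\|\nabla R\|_*/\sqrt n$, and so the second bound. It also gives
$$\nabla_X\scal=2\sum_{p,q}\nabla_pR(X,e_q,e_p,e_q)\le2n^{3/2}\|\nabla R\|_*,$$
and so the third.
\end{proof}

\begin{proposition}\label{alg}
On $[0,t_0]$, for orthonormal $X,Y$,
\begin{align}
\E_w|A_{Xw}|^2&\le C\big(E(X,X)+1/n\big),\label{A1}\\
|A_{XY}|^2&\le\tfrac19\big(K(X,Y)+2\big)^2+C\big(\omega+E(X,X)+E(Y,Y)\big).\label{A2}
\end{align}
Moreover $\|L\|\le1+C\omega$, $\ \tr L^2\le C\omega n$, and $\|\Box L-2L^2+2L\|\le C\sqrt\omega$.
\end{proposition}

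\begin{proof}
Let $S=R-\I$. For unit $u$ the matrix $S_u=S(u,\cdot,u,\cdot)$ lies between $0$ and $4$, so $\E_u|S_uX|^2\le4E(X,X)$. A quadratic form $T$ satisfies $\E_uT(u,u)^2\ge n^{-2}\sum T_{pq}^2$. We apply this to the symmetric parts $T^r$ of the forms $S(X,\cdot,e_r,\cdot)$. Since $S(X,e_p,e_r,e_q)=\frac23(T^r_{pq}-T^q_{pr})$, we obtain \eqref{A1}. Summing over $X$ gives $\sum R_{ijkl}^2\le C\omega n^3$, which is the bound on $\tr L^2$.

Put the restriction of $A_{XY}$ to $\{X,Y\}^\perp$ in normal form, with planes $u_i\wedge v_i$ and singular values $\sigma_i$. For the frame $(X,Y,u_i,v_i)$, \eqref{berger} gives $\Sigma_-\ge8$. Also $K(u_i,v_i)\le4+C(\delta+E(u_i,u_i))$. Thus $\sigma_i\le\frac13(K(X,Y)+2)+\epsilon_i$, where $0\le\epsilon_i\le C$ and the mean of the $\epsilon_i$ is at most $C(\omega+E(X,X)+E(Y,Y))$. This proves \eqref{A2}.

If $J$ has normal form $Ju_i=a_iv_i$, then $LJ=\frac1n\sum a_iA_{u_iv_i}$. By \eqref{A2}, \eqref{flag} and the Cauchy--Schwarz inequality, $\|L\|\le1+C\omega$.

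Finally, the first term of $Q(R)$ contributes $\frac{2n}mL^2$ to $\Box L$. The other two contribute
$$\frac2{mn^2}\sum R(e_i,e_p,e_k,e_q)R(Je_i,e_p,Je_k,e_q)$$
to $\la(\Box L)J,J\ra$. For $|J|=1$ this is at most $Cn^{-3}(\omega n^3)^{1/2}(n^3)^{1/2}$ in absolute value.
\end{proof}

\begin{proposition}\label{par}
At time $t_0$, for $|J|\le1$,
$$\E_u|(\nabla_uL)J|^2\le C\big(|NJ|+\sqrt\omega\big)^{1/2}.$$
\end{proposition}

\begin{proof}
Let $f=\la NJ,J\ra+C_1\sqrt\omega$ and $G=\frac1m\sum_p|(\nabla_pL)J|^2$. Since $N\ge-C\omega$, for large $C_1$ we have $|NJ|^2+|\la NJ,J\ra|+\sqrt\omega\le Cf$. On $[t_0/2,t_0]$, Propositions \ref{shi} and \ref{alg} give
$$\Box f\ge-Cf,\qquad\Box|NJ|^2\le C\sqrt f-2G,\qquad\Box G\le C .$$
Let $0<\sigma\le t_0/2$ and $s=t-t_0+\sigma\in[0,\sigma]$. Then $\Box(sG+|NJ|^2)\le C\sigma+Cf/\sigma$. For a large constant $\Lambda$ the maximum principle yields
$$sG+|NJ|^2\le\Lambda e^{\Lambda s/\sigma}f+\Lambda\sigma s .$$
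Hence $G\le Cf/\sigma+C\sigma$ at time $t_0$. Now take $\sigma=\min(\sqrt f,t_0/2)$.
\end{proof}

\section{\bf Planes of zero complex sectional curvature}

We begin with an approximate version of Hurwitz's theorem that there are no composition algebras of large dimension.

\begin{proposition}\label{hurwitz}
There is $\eta_0>0$ with the following property. Let $V_1,V_2,V_3$ be Euclidean spaces of dimension $d\ge1/\eta_0$, and let $T$ be a trilinear form on them with $|T(x,y,z)|\le|x||y||z|$. Then $\sum T_{ijk}^2<(1-\eta_0)d^2$.
\end{proposition}

\begin{proof}
Suppose that $\sum T_{ijk}^2\ge(1-\eta)d^2$ and $d\ge1/\eta$. For $a,b$ in two different spaces define $ab=ba$ in the third by contraction with $T$. Then $|ab|\le|a||b|$.

By \emph{letters} we mean independent random unit vectors, and by a \emph{word} a bracketed product of distinct letters. Multiplication by a word is a contraction. So, by induction, every word has covariance at most $1/d$, which is the covariance of a letter. It follows that $\E(|W|^2-|aW|^2)\le\eta$ for a word $W$ and a new letter $a$. Hence a word with seven letters has
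\begin{equation}\label{word}
\E|W|^2\ge1-6\eta .
\end{equation}

For vector valued multilinear expressions in letters write $F\simeq F'$ if $\E|F-F'|^2\le C\eta$. For scalar expressions we require $d\,\E|F-F'|^2\le C\eta$. Pairing with a new letter converts one notion into the other. Such relations survive multiplication by a new letter. By the covariance bound, they also survive the replacement of a letter by a word in new letters.

Write $a(ab)=|a|^2b-P(a)b$. Then $0\le P(a)\le|a|^2$, and $\E\tr P(a)\le\eta d$ for a letter $a$. If $a,a'$ are letters in the same space, then $a\pm a'$ have uniformly distributed directions and $\E\la a,a'\ra^2=1/d$. Polarization therefore gives
\begin{equation}\label{anti}
a(a'b)\simeq-a'(ab),\qquad\text{equivalently}\qquad\la ab,a'b'\ra\simeq-\la a'b,ab'\ra .
\end{equation}
Let $[aa']$ denote the operator $b\mapsto a(a'b)$. Its transpose is $[a'a]\simeq-[aa']$.

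Let $x,x'\in V_1$, $y,y'\in V_2$ and $z,z'\in V_3$ be letters. By \eqref{anti},
$$\la[yy'][zz']x,x'\ra=\la z(z'x),(yx')y'\ra\simeq-T(y'z,z'x,x'y).$$
The right side is unchanged when $x,y,z$ and $x',y',z'$ are permuted cyclically. Hence
\begin{equation}\label{cyc}
\la[yy'][zz']x,x'\ra\simeq\la[xx'][yy']z,z'\ra=\la[z''z']x,x'\ra,\qquad z''=[yy']z .
\end{equation}
Up to $\simeq$, the middle expression is skew in $x,x'$. Therefore $[yy']$ and $[zz']$ anticommute on $V_1$.

Substitute $x=[z_1z_2]x_0$ in \eqref{cyc}, with new letters $z_1,z_2\in V_3$ and $x_0\in V_1$. By \eqref{anti}, the operators $[zz'][z_1z_2]$ and $[z''z'][z_1z_2]$ are symmetric up to $\simeq$. The first of them commutes with the skew operator $[yy']$. So the left side of \eqref{cyc} becomes skew in $x_0,x'$, while the right side becomes symmetric. Thus $[yy'][zz'][z_1z_2]x_0\simeq0$. For small $\eta$ this contradicts \eqref{word}.
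\end{proof}

\begin{theorem}\label{null}
At time $t_0$, let $v$ be unit decomposable complex bivectors with $R(v,\bar v)\lesssim0$. Then $(E\odot g)(v,\bar v)\approx0$, and $\lambda\gtrsim1$ at the base points.
\end{theorem}

\begin{proof}
It is enough to prove this with all limits taken along an arbitrary nonprincipal ultrafilter.

\emph{Step 1. Null frames.} Call a sequence of orthonormal four-frames \emph{null} if $v=\frac12(e_1+ie_2)\wedge(e_3+ie_4)$ satisfies $R(v,\bar v)\lesssim0$. By \eqref{remainder} we may assume that the given $v$ comes from a null frame. Steps 1--4 apply to every null frame.

On all unit decomposable bivectors consider the functions $k=R(v,\bar v)$ and $q=(\Box R)(v,\bar v)$. Corollary \ref{lip} gives $|\Box q|\le C$. With $s=t-t_0+\sigma$ as before, $\Box(k-sq+Cs^2)\ge0$. By Corollary \ref{almost}, at time $t_0$ we get $\sigma q\le k+C\delta^2+C\sigma^2$ for every $\sigma\le t_0/2$. So a null frame satisfies
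\begin{equation}\label{stat}
\tfrac1nQ(R)(v,\bar v)\lesssim0 .
\end{equation}

Give the span of the frame the complex structure $e_1^*=e_2$, $e_3^*=e_4$. Call unit vectors $X,Y$ in this span a \emph{real pair} if $Y\perp X,X^*$. Then $(X,X^*,Y,Y^*)$ defines the same complex plane, so it is also null. By \eqref{remainder} and \eqref{flag},
$$K(X,Y)\approx h(X,X)\approx a,\qquad K(X,X^*)\approx4a .$$
Here $a\in[1,1.1]$ is the limit of one quarter of the trace of $h$ on the span, so it does not depend on the pair.

\emph{Step 2. Equality in the second variation.} Let $\mathcal M$ be the algebra of bounded sequences of real $n\times n$ matrices, modulo those with $|T|\approx0$. Its complexification is the tracial ultraproduct, a finite von Neumann algebra with faithful trace $\tau$ \cite[Appendix A]{SS}. Spectral projections exist in $\mathcal M$ and are represented by sequences of projections. The left and right supports of an element have the same trace, which we denote by $\rk$. Sequences of bounded rank vanish in $\mathcal M$. In Steps 2--5, matrix relations are meant in $\mathcal M$.

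By \eqref{flag}, for unit $X$ in the span,
$$a\le K_X\le4a,\qquad h\le K_X\le4h,\qquad 1\le h\le1.1 .$$
The second variation argument of Section 2 passes to the limit, since it concerns polynomials in $s$ with bounded coefficients. Hence the first matrix in \eqref{second} is nonnegative for real pairs, and the second for pairs $(X,X^*)$. By \eqref{block}, each of the three terms of $D_-$, respectively of $D_+$, is then nonnegative.

Every curvature tensor $T$ satisfies
$$3T(v,\bar v)=4\,\E\,T(X,Y,X,Y)-\E\,T(X,X^*,X,X^*),$$
where we average over real pairs. Indeed, both sides are $U(2)$-invariant. The invariant curvature tensors on $\C^2$ are spanned by those of $S^4$ and $\C P^2$, and for these the identity is clear. We apply it to $Q(R)$. The terms $\tau(hK_X)$ in \eqref{twoways} cancel, and \eqref{stat} becomes $4\E D_-+\E D_+\le0$. By continuity, $D_-=0$ for every real pair and $D_+=0$ for every pair $(X,X^*)$.

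\emph{Step 3. The structure of equality.} Let $\Pi_X$ be the spectral projection of $K_X$ at $4a$. For a real pair, $D_-=0$ and \eqref{block} give
\begin{equation}\label{real}
(K_X-a)(K_Y-h)=0,\qquad H^tH=3a(K_Y-h),\qquad H=\Pi_XH .
\end{equation}
Since $\Pi_Y(K_Y-h)\Pi_Y\ge2\Pi_Y$, we obtain $\tau(\Pi_Y)\le\rk(K_Y-h)\le\tau(\Pi_X)$. We may exchange $X$ and $Y$, and we may replace $X$ by $X^*$. So $\tau(\Pi_U)$ and $\rk(K_U-h)$ have one common value $f$ for $U=X,X^*,Y,Y^*$.

Let $P\ge\Pi_X$ be the support of $K_X-a$. From $D_+=0$ we get $K_{X^*}P=4hP$. Hence $P(K_{X^*}-h)P\ge3P$ and $\tau(P)\le f$, so that $P=\Pi_X$. Next,
$$4aP=PK_XP\le4PhP=PK_{X^*}P\le4aP .$$
Thus $\Pi_{X^*}=\Pi_X$ and $hP=aP$. Now $K_X-h=3aP+(a-h)$ has rank $f$, and $a-h$ is supported in $1-P$. It follows that
\begin{equation}\label{struct}
h=a,\qquad K_X=K_{X^*}=a+3a\Pi_X .
\end{equation}

Put $\Pi=\Pi_{e_1}$ and $\Pi'=\Pi_{e_3}$. For a real pair we have $K_X+K_Y=\frac12\sum K_{e_i}$, so $\Pi_X+\Pi_Y=\Pi+\Pi'$. By \eqref{real}, $\Pi_X\Pi_Y=0$ and $H/3a$ is a partial isometry from $\Pi_Y$ onto $\Pi_X$. So $A_{XY}=\frac13(H-H^t)$ is supported in $\Pi+\Pi'$. The same holds for $A_{12}-A_{34}$, because
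$$2(e_1\wedge e_2-e_3\wedge e_4)=(e_1+e_3)\wedge(e_2-e_4)+(e_1-e_3)\wedge(e_2+e_4).$$
For the pair $(e_1,e_2)$, $D_+=0$ gives $B=0$ and $|H|^2=9a^2\tau(1-\Pi)$. By \eqref{block},
\begin{equation}\label{hol}
A_{12}^tA_{12}=4a^2(1-\Pi),\qquad\text{and likewise}\qquad A_{34}^tA_{34}=4a^2(1-\Pi').
\end{equation}
Hence $A_{12}\Pi'=(A_{12}-A_{34})\Pi'$ has range in $\Pi+\Pi'$ and is annihilated by $\Pi$. We conclude that
\begin{equation}\label{mult}
|\Pi'A_{12}\Pi'|^2=4a^2f .
\end{equation}

\emph{Step 4. We show that $f=0$.} Suppose that $f>0$. Represent $\Pi$ and $\Pi'$ by projections of the same rank $d$, orthogonal to each other and to the frame. Then $d/n\to f$.

Let $H$ belong to the pair $(e_1,e_3)$. For a random unit vector $u$ in the range of $\Pi$, let $u'$ be the normalization of $-\Pi'H^tu$. As $f>0$, any sequence $T$ that vanishes in $\mathcal M$ has $\E|Tu|^2\approx0$. So, uniformly on sets of $u$ of measure tending to $1$, the orthonormal frame $(e_1,u,e_3,u')$ satisfies
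$$K_{12}\approx K_{34}\approx4a,\qquad K_{13}\approx K_{14}\approx K_{23}\approx h(u',u')\approx a,$$
$$R_{1234}=-\tfrac13\big(H(u,u')+2H(u',u)\big)\approx2a .$$
By \eqref{berger} and \eqref{flag} we have $\Sigma_+\lesssim32a$, and so $K_{24}\lesssim a$. Thus this frame is null.

Its projections are again $\Pi$ and $\Pi'$, since they depend only on $e_1$ and $e_3$. We apply \eqref{mult} to it and average over $u$. For the form $T(u,x,y)=R(e_1,u,x,y)$ on the ranges of $\Pi,\Pi',\Pi'$ this gives
$$d^{-2}\sum T_{ijk}^2\approx4a^2\ge4 .$$
But $|T|\le2+27t_0$ on unit vectors, and $27t_0<\eta_0$. This contradicts Proposition \ref{hurwitz}.

\emph{Step 5. Conclusion.} Now $K_X=a$ for every unit $X$ in the span. Taking the trace gives $1+E(X,X)\approx a$. On the other hand $1+\theta E(X,X)\approx a$, and $\theta<1$. Hence $a=1$ and $E(X,X)\approx0$, which is the first assertion.

By Step 3, every null frame has $A_{12}=A_{34}$. By \eqref{hol}, $J=\frac12A_{12}$ satisfies $J^tJ=1$. For most unit vectors $u$, the frame $(e_1,e_2,u,Ju)$ is then almost orthonormal, with $R_{1234}\approx2$ and $K_{13}\approx K_{14}\approx K_{23}\approx K_{24}\approx1$. Its orthonormalization is null, so $A_{u,Ju}=A_{12}=2J$. Averaging over $u$ gives $|LJ-J|\approx0$, and so $\lambda\gtrsim1$.
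\end{proof}

\begin{corollary}\label{start}
For every $\eta>0$ there is $\beta_0>0$ such that, for each fixed $0<\beta\le\beta_0$, all unit decomposable $v$ at time $t_0$ satisfy
$$R(v,\bar v)\ge\beta\big[(E\odot g)(v,\bar v)+(1-\lambda)_+-\eta\big].$$
\end{corollary}

\begin{proof}
By the theorem there is $c>0$ such that the bracket is at most $-\eta/2$ whenever $R(v,\bar v)\le c$. In that case use Corollary \ref{almost}. The bracket never exceeds $10$, so we may take $\beta_0=c/10$.
\end{proof}

\section{\bf Non-convergence implies extremal curvature at most points}

After time $t_0$ we have no upper curvature bound. In its place we use an invariant set built from the transformation of B\"ohm and Wilking. For a curvature tensor $V$ let $r=\Ric(V)$, $\bar r=\tr r/n$ and $r_0=r-\bar rg$. Put
$$\ell(V)=V+b\,r_0\odot g+a\,\bar r\,g\odot g,\qquad 2a=2b+(n-2)b^2,\quad0<b\le1/n .$$
For these parameters, \cite[Theorem 2]{BW} states that
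\begin{equation}\label{BW}
\ell^{-1}Q(\ell V)=Q(V)+2a\,r\odot r+2b^2r_0^2\odot g+c\,\tr(r_0^2)\I,\qquad c=c(n,b)\ge0 .
\end{equation}

\begin{theorem}\label{mean}
Suppose that $g(t)$ never has positive complex sectional curvature. Let $\mu$ be the normalized volume measure of $g(t_0)$. Then at time $t_0$
$$\int_M\big(\rho+(1-\lambda)_+\big)\,d\mu\to0 .$$
\end{theorem}

\begin{proof}
Fix $T\ge3$ and let $\eta=e^{-6T}$. Then fix a small $\beta\le\beta_0(\eta)$. Let
$$\chi=2\beta\eta\,e^{5(t-t_0)},\qquad b=(\beta-2\chi)/m,$$
so that $\chi\le\beta/4$ for $t\le T$. Let $\psi$ solve $\Box\psi=0$ with $\psi(t_0)=\beta(1-\lambda)_+$. Put
$$\phi=\chi-\psi,\qquad V=\ell^{-1}(R-\I),\qquad U=V+(1+\phi)\I .$$
We claim that, as long as the flow exists and $t_0\le t\le T$,
\begin{equation}\label{inv}
U\in\cC,\qquad r\ge0 .
\end{equation}

At time $t_0$ we have
$$U(v,\bar v)\ge R(v,\bar v)-\beta(E\odot g)(v,\bar v)-C\beta^2+\phi,\qquad \tfrac{1+(n-2)b}m\,r\ge E-3\beta\rho g .$$
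So for small $\beta$, \eqref{inv} holds initially by Corollary \ref{start} and Theorem \ref{flagthm}.

We next compute $\Box V$. We use \eqref{BW}, together with $\ell(\I)=(1+2ma)\I$ and
$$Q(V+k\I)=Q(V)+2k\,r\odot g+2mk^2\I .$$
The result is
\begin{multline}\label{V}
m\Box V=Q(V)+2r\odot g-2mV+2a\,r\odot r+2b^2r_0^2\odot g+c\tr(r_0^2)\I\\+x\,r_0\odot g+y\,\bar r\,g\odot g .
\end{multline}
The last two terms come from the time derivative of $\ell^{-1}$, and
$$x=\frac{10\chi}{1+(n-2)b},\qquad y=\Big(1-\frac{2a}{1+2ma}\Big)x .$$
Thus $5\chi\le x\le10\chi$ and $0\le x-y\le3bx$. In terms of $U$,
\begin{multline*}
m\Box U=Q(U)-2mU+2a\,r\odot r+(y-2\phi)\,r\odot g+c\tr(r_0^2)\I\\+\big(2b^2r_0^2+(x-y)r_0\big)\odot g+m\big(5\chi-2\phi(1+\phi)\big)\I .
\end{multline*}

Assume \eqref{inv}, and note that $-1\le\phi\le\chi$. If $U(v,\bar v)=0$, then the first line is nonnegative on $v$ by \eqref{NW}. By completing the square, the second line is at least $(m\chi-225\chi^2)\I\ge0$.

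If $r(X,X)=0$ for a unit vector $X$, then $(V*r)(X,X)\ge-(1+\phi)\tr r$. Since $\Ric(Q(V))=2V*r$, the trace of \eqref{V} gives
$$m(\Box r)(X,X)\ge\big(-2n\phi+2my-(n-2)x\big)\bar r\ge0 .$$
The conditions \eqref{inv} are convex in $(V,\chi,\psi)$. Hamilton's maximum principle \cite{H86} now proves the claim.

Suppose that the flow becomes singular at a time at most $T$. Since $U\in\cC$ and $a-b$ is bounded below by a positive number, we have
$$R+C'\I-c'\scal\I\in\cC,$$
with positive constants depending on $n$ and $\beta$. By Perelman's noncollapsing theorem \cite{P} there is a complete blow-up limit of bounded curvature, with $\scal>0$ and $R-c'\scal\I\in\cC$. Every such manifold is compact \cite{BS3} (see \cite{DLSST} for a stronger result). Then $g(t)$ has positive complex sectional curvature at some time, contrary to our hypothesis.

So the flow exists on $[0,T]$. By \eqref{inv},
$$R+\phi\I=U+b\,r\odot g+(a-b)\bar r\,g\odot g\in\cC .$$
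Hence $\phi(p,T)\ge0$ at some point $p$. Let $d\nu=w\,d\mathrm{vol}$ be the conjugate heat kernel measure at time $t_0$ based at $(p,T)$. The inequality $\psi(p,T)\le\chi(T)$ gives
$$\int(1-\lambda)_+\,d\nu\le2e^{-T}.$$
Perelman's functional satisfies $\mathcal F'\ge\frac2n\mathcal F^2$ along the unnormalized flow \cite[\S1]{P}. So it is at most $n/2$ divided by the remaining time. In our normalization this says
$$\frac1{nm}\int\frac{|\nabla w|^2}w\,d\mathrm{vol}+\int\rho\,d\nu\le\frac1{1-e^{-2(T-t_0)}}-1\le Ce^{-2T}.$$

It remains to replace $\nu$ by $\mu$. Since $\Ric\ge m$, a $1$-Lipschitz function $F$ on $(M,g(t_0))$ satisfies the Bakry--\'Emery bound $|\nabla e^{s\Delta}F|\le e^{-ms}$. Therefore
$$\Big|\int F\,d\nu-\int F\,d\mu\Big|\le\int_0^\infty e^{-ms}ds\int|\nabla w|\,d\mathrm{vol}\le Ce^{-T}.$$
By Corollary \ref{lip}, $\rho$ and $\lambda$ are $C$-Lipschitz. So the integral in the theorem is eventually at most $Ce^{-T}$, with $C$ independent of $T$. Since $T$ is arbitrary, the theorem follows.
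\end{proof}

\section{\bf Extremal curvature implies $p_1\neq0$}

\begin{theorem}\label{pont}
If $\int(\rho+(1-\lambda)_+)\,d\mu\to0$ at time $t_0$, then $p_1(M)\neq0$ in $H^4(M;\R)$.
\end{theorem}

We work with the metric $g(t_0)$. Choose a point $x$ with law $\mu$ and a random unit vector $u\in T_xM$, and let $\gamma(s)=\exp_x(su)$ for $0\le s\le\pi/2$. By parallel transport we regard tensors along $\gamma$ as functions of $s$ with values in tensors on $T_xM$. For $\xi\perp u$ let $Y_\xi$ be the Jacobi field with $Y_\xi(0)=0$ and $Y_\xi'(0)=\xi$.

In this section $\approx$ and $\lesssim$ allow errors that tend to zero in the mean over all random choices and over $s$. For matrices the error is measured by $|\cdot|$. By Liouville's theorem, $(\gamma(s),\gamma'(s))$ has the same law as $(x,u)$. In particular $\omega\approx0$ and $E(u,u)\approx0$ along $\gamma$.

Let $J=J(x)$ be $\lambda$ times a unit eigenvector of $L$ for the eigenvalue $\lambda$, chosen measurably. Then $\|J\|\le C$, $|J|\approx1$ and $L(0)J\approx J$. We apply \eqref{A2} and \eqref{flag} to the planes of the normal form of $L(0)J$. This shows that its singular values exceed $1$ by $o(1)$ on average. Their mean square tends to $1$, so $J^tJ\approx1$.

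\begin{proposition}\label{geod}
Let $w\perp u$ be a further random unit vector. Then along $\gamma$
\begin{gather}
Y_w\approx\sin s\;w,\quad Y_{Jw}\approx\sin s\;Jw,\quad A_{uw}\approx A_{u,Jw}\approx0,\quad A_{w,Jw}\approx2J,\label{wfacts}\\
A_{u,Ju}\approx2J,\qquad\sup_s|Y_{Ju}-\sin s\cos s\;Ju|\approx0 .\label{ufacts}
\end{gather}
Here $Jw$ is understood to be projected to $u^\perp$, which changes it by $o(1)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Uniform concentration.} We use Milman's net argument. At any point let $\mathcal K=\{LJ_1:|J_1|\le C\}$. Since $\tr L^2\le C\omega n$, this set has an $\epsilon$-net with at most $(C/\epsilon)^{C\omega n/\epsilon^2}$ elements. Let $\Phi(J_1,J_2,u)$ be bounded and $C$-Lipschitz in each variable. By L\'evy's inequality, for fixed $J_1,J_2$ it differs from $\E_u\Phi$ by more than $\epsilon$ with probability at most $Ce^{-\epsilon^2n/C}$. As $\omega\approx0$,
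$$\sup_{J_1,J_2\in\mathcal K}|\Phi-\E_u\Phi|\approx0 .$$
By Liouville's theorem this holds at $(\gamma(s),\gamma'(s))$. We apply it to the four functions
$$\la(\nabla_uL)J_1,J_2\ra,\qquad|(\nabla_uL)J_1|,\qquad|(LJ_1)u|^2,\qquad E\big((LJ_1)u,(LJ_1)u\big).$$
Write $L'=\nabla_{\gamma'}L$. With Proposition \ref{par} we find, uniformly for $J_1\in\mathcal K$,
\begin{gather}
\|LL'L\|\approx0,\qquad|L'J_1|\lesssim C|NJ_1|^{1/4},\label{u1}\\
|(LJ_1)u|\approx|LJ_1|,\qquad E\big((LJ_1)u,(LJ_1)u\big)\approx0 .\label{u2}
\end{gather}

\emph{Step 2. We show that $L(s)J\approx J$.} Solve $F'=L'F$ with $F(0)=J$. Then $|F|\le C$ and
$$(NF)'=-LL'LF-LL'(NF).$$
By \eqref{u1} and Gronwall's lemma, $NF\approx0$. Thus $F\approx LF\in\mathcal K$, and \eqref{u1} gives $F'\approx0$. Hence $F\approx J$ and $L(s)J\approx J$.

We can now prove \eqref{wfacts}. On $u^\perp$ we have $K_u\ge1$, and the normalized trace of $K_u-1$ is $E(u,u)\approx0$. So $K_uw\approx w$ and $K_uJw\approx Jw$, which gives the two Jacobi fields. The relations $A_{uw}\approx A_{u,Jw}\approx0$ follow from \eqref{A1}. Finally $\E_w\la A_{w,Jw},J\ra\approx2\la LJ,J\ra\approx2$, while $|A_{w,Jw}|\lesssim2$ by \eqref{A2} and \eqref{flag}. Hence $A_{w,Jw}\approx2J$.

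Let $e(s)=(L(s)J)u$. By \eqref{u2} with $J_1=LJ$, we have $|e|\approx1$ and $E(e,e)\approx0$. Also $\la A_{ue},J\ra=2|e|^2\approx2$. By \eqref{flag}, the operator $\Gamma=4-K_u$ on $u^\perp$ is bounded below by $-C(\delta+E(u,u))$. So \eqref{A2} forces $K(u,e)\approx4$ and $|A_{ue}|\approx2$. Therefore
\begin{equation}\label{e}
A_{ue}\approx2J,\qquad\Gamma e\approx0 .
\end{equation}

\emph{Step 3. We show that $e(s)\approx Ju$.} This does not follow from Step 2, because $L(s)$ depends on $u$. Fix $x$ and $s$, and define a one-form on the unit sphere of $T_xM$ by
$$\alpha(\xi)=\int_0^s\la A_{uY_\xi},J\ra=2\int_0^s\la e,Y_\xi\ra .$$
Up to sign, $\int_0^sA_{uY_\xi}$ is the connection form in the radial gauge. It is bounded in operator norm, and it is $\approx0$ for $\xi=w$. So the structure equation and \eqref{wfacts} give
$$d\alpha(w,Jw)\approx\la A_{Y_wY_{Jw}},J\ra\approx2\sin^2s .$$
On the sphere, $\xi(u)=Ju$ is a Killing field, so $\nabla^*\nabla\xi=(n-2)\xi$. Moreover $\E_wd\alpha(w,Jw)=\frac2m\sum_i(\nabla_i\alpha)(\nabla_i\xi)$. Integration by parts in $u$ now yields $\E\,\alpha(Ju)\approx\sin^2s$. With $Y=Y_{Ju}$ and $y=\sin s\cos s$, this reads
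\begin{equation}\label{flux}
\E\int_0^s\big(\la e,Y\ra-y\big)\approx0 .
\end{equation}

Write $e=Ju+d$ and $Y=y\,Ju+Z$, and put $\Psi(s)=\int_0^sy|d|^2$. By \eqref{e}, $\Gamma Ju\approx-\Gamma d$. Hence $Z$ and $z=\la Z,Ju\ra$ satisfy
$$Z''+4Z\approx\Gamma(Z-yd),\qquad z''+4z\approx-\la Z-yd,\Gamma d\ra,$$
with zero initial data. It follows that
$$|Z|\lesssim C\int_0^sy|d|\le Cs\Psi^{1/2},\qquad|z|\lesssim C\Psi+C\int_0^s|d||Z| .$$
On the other hand $\la e,Y\ra-y\approx-\frac12y|d|^2+z+\la d,Z\ra$. So \eqref{flux} gives
$$\E\Psi(s)\lesssim C\,\E\int_0^s\big(\Psi+|d||Z|\big).$$

Fix $s_1<\pi/2$. On $[0,s_1]$ the function $s^2/y$ is bounded. So for any $\epsilon>0$ we have there $|d||Z|\lesssim\epsilon y|d|^2+C(\epsilon,s_1)\Psi$. Taking $\epsilon$ small, we get $\E\Psi\lesssim C(s_1)\int_0^s\E\Psi$. By Gronwall's lemma, $\Psi\approx0$ on $[0,s_1]$. Since $s_1$ is arbitrary, $d\approx0$, and then $\sup_s|Z|\approx0$. Together with \eqref{e} this proves \eqref{ufacts}.
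\end{proof}

\begin{proof}[Proof of Theorem \ref{pont}]
The four-form
$$\Omega(X_1,X_2,X_3,X_4)=\la A_{12},A_{34}\ra-\la A_{13},A_{24}\ra+\la A_{14},A_{23}\ra$$
is closed, is bounded on unit vectors, and represents a nonzero multiple of $p_1(M)$. We shall integrate it over an approximate complex projective plane.

Since $J^tJ\approx1$, there is an orthogonal splitting $T_xM=\C^k\oplus\R^l$, with $l\le1$, such that $J\approx i\oplus0$. Let $\iota:\C^2\to T_xM$ be a random linear map whose first component is complex linear and whose second component is real linear. We take all the real coefficients to be independent centered Gaussians of variance $1/n$. With probability tending to $1$ the map $\iota$ is almost an isometry, and we discard the remaining event. Define
$$f:[0,\pi/2]\times S^3\to M,\qquad f(s,\zeta)=\exp_x\big(s\,\iota\zeta/|\iota\zeta|\big).$$
This map is $C$-Lipschitz.

Let $\zeta,\zeta'$ be a unitary basis of $\C^2$. Then $\iota\zeta$ and $\iota\zeta'$ are independent and rotationally invariant. So $u=\iota\zeta/|\iota\zeta|$ and the normalized projection $w$ of $\iota\zeta'$ to $u^\perp$ have exactly the law used in Proposition \ref{geod}. The derivatives of $u$ in the directions $i\zeta,\zeta',i\zeta'$ are $\approx Ju,w,Jw$. Hence
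$$f^*\Omega(\partial_s,i\zeta,\zeta',i\zeta')\approx4\sin^3s\cos s,$$
and $f_1=f(\pi/2,\cdot)$ satisfies $df_1(i\zeta)\approx0$. By Fubini's theorem we can choose $x$ and $\iota$ so that
$$\int f^*\Omega\to2\pi^2,\qquad\int_{S^3}|df_1(i\zeta)|\to0 .$$

The diameter of the image under $f_1$ of a Hopf circle is a $C$-Lipschitz function on $S^2$. Its mean tends to zero, so it tends to zero uniformly. The injectivity radius of $M$ is at least $\pi/3$, by Klingenberg's theorem if $n$ is even and by \cite{AM1,AM2} if $n$ is odd. So the image of the circle through $\zeta$ has a center of mass $c(\zeta)$ \cite{K}, defined by
$$\int_0^{2\pi}\exp_{c(\zeta)}^{-1}f_1(e^{i\vartheta}\zeta)\,d\vartheta=0 .$$
By the implicit function theorem and Jacobi field comparison, $c$ is smooth and $C$-Lipschitz. Let $G$ be the homotopy from $f_1$ to $c$ along short geodesics. It is $C$-Lipschitz and the lengths of its tracks tend to zero. Thus $\int G^*\Omega\to0$.

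Suppose that $\Omega=d\Xi$. Since $f(0,\cdot)$ is constant and $c$ factors through $S^2$, Stokes' theorem gives
$$\int f^*\Omega+\int G^*\Omega=\int_{S^3}c^*\Xi=0 .$$
The left side tends to $2\pi^2$, which is a contradiction.
\end{proof}

\section{\bf The sphere theorems}

\begin{proof}[Proof of Theorem \ref{high}]
A spherical space form has $p_1=0$ in real cohomology. Suppose that the converse fails for every $\epsilon$ and $n_0$. Passing to universal covers, we obtain a sequence as in Section 2 with $p_1=0$, whose Ricci flows never have positive complex sectional curvature. This contradicts Theorems \ref{mean} and \ref{pont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\epsilon\le10^{-6}$. By \cite{AM1}, the universal cover is a rational homology sphere in both cases. Theorem \ref{high} then covers $n\ge n_0$, and Hamilton's theorems \cite{H82,H88} cover $n\le3$.

For each of the finitely many remaining dimensions we use the argument of Petersen and Tao \cite{PT}, which we recall. Let $M_j^n$ be simply connected rational homology spheres with $1\le K\le4+\epsilon_j$ and $\epsilon_j\to0$. Their Ricci flows exist on a common interval $[0,t_1]$, with $\frac12\le K\le5$. Initially $R+\epsilon_j\I$ is $1/4$-pinched, and so lies in $\cC$. By \eqref{NW}, $R+\epsilon_je^{C(n)t}\I\in\cC$ on $[0,t_1]$.

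The diameters are bounded above and the injectivity radii are bounded below. So a subsequence converges on $(0,t_1]$ to a flow on a rational homology sphere, with $K>0$ and $R\in\cC$. By Berger's classification its holonomy group is $SO(n)$. By the strong maximum principle of \cite{BS2}, the set of complex planes of zero curvature is invariant under parallel transport. It is therefore empty, since otherwise the scalar curvature would vanish. Thus for large $j$ the flow on $M_j$ acquires positive complex sectional curvature.

This gives a constant $\epsilon(n)>0$ for each $4\le n<n_0$. The least of these finitely many numbers, $10^{-6}$, and the constant of Theorem \ref{high} is the required $\epsilon$.
\end{proof}

\begin{thebibliography}{DLSST}

\bibitem[AM1]{AM1} U. Abresch and W. T. Meyer, \emph{A sphere theorem with a pinching constant below $1/4$}, J. Differential Geom. 44 (1996).

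\bibitem[AM2]{AM2} U. Abresch and W. T. Meyer, \emph{Injectivity radius estimates and sphere theorems}, in Comparison Geometry, MSRI Publ. 30, 1997.

\bibitem[AN]{AN} B. Andrews and H. Nguyen, \emph{Four-manifolds with $1/4$-pinched flag curvatures}, Asian J. Math. 13 (2009).

\bibitem[Be]{Be} M. Berger, \emph{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}, Ann. Inst. Fourier 33 (1983).

\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[BS1]{BS1} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009).

\bibitem[BS2]{BS2} S. Brendle and R. Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008).

\bibitem[BS3]{BS3} S. Brendle and R. Schoen, \emph{Sphere theorems in geometry}, Surveys in Differential Geometry XIII, 2009.

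\bibitem[DLSST]{DLSST} A. Deruelle, M.-C. Lee, F. Schulze, M. Simon and P. M. Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem[H82]{H82} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem[H86]{H86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[H88]{H88} R. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. 71 (1988).

\bibitem[H93]{H93} R. Hamilton, \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. 37 (1993).

\bibitem[K]{K} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977).

\bibitem[M]{Mok} N. Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. 27 (1988).

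\bibitem[NWi]{NWi} L. Ni and B. Wilking, \emph{Manifolds with $1/4$-pinched flag curvature}, Geom. Funct. Anal. 20 (2010).

\bibitem[NW]{NW} L. Ni and J. Wolfson, \emph{Positive complex sectional curvature, Ricci flow and the differential sphere theorem}, arXiv preprint, 2007.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[PT]{PT} P. Petersen and T. Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[SS]{SS} A. Sinclair and R. Smith, \emph{Finite von Neumann Algebras and Masas}, Cambridge University Press, 2008.

\bibitem[YZ]{YZ} S.-T. Yau and F. Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. 103 (1991).

\end{thebibliography}

\end{document}
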